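\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\bdry}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\interior}{\operatorname{int}}

\begin{document}
\title[Gropes and solvability]{Gropes, solvability, and links in homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cochran, Orr and Teichner proved that a knot which bounds a symmetric grope of height $h+2$ in the 4-ball is $h$-solvable. We prove a converse, for links and at every height. A link bounds such a grope if and only if it has an $h$-solution in which half of the hyperbolic basis is nullhomologous in a certain solvable quotient of the fundamental group. In particular every $n.5$-solvable link bounds a grope of height $n+2$. Thus the solvable, Whitney tower and grope filtrations interleave and have the same intersection. As an application we answer a question of Davis: every link in a homology sphere is grope concordant, at any prescribed height, to a link in $S^3$.
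\end{abstract}

\maketitle

\section{Introduction and statement of results}

A link in $S^3$ is \emph{(topologically) slice} if its components bound disjoint locally flat disks in $B^4$. Cochran, Orr and Teichner \cite{COT03} introduced three ways to approximate this condition, each indexed by half integers. A link lies in $\G_h$ if it bounds disjointly embedded symmetric gropes of height $h$ in $B^4$. It lies in $\W_h$ if it bounds a symmetric Whitney tower of height $h$ in $B^4$. It lies in $\F_h$, and is called \emph{$h$-solvable}, if its zero surgery bounds a 4-manifold resembling the exterior of a system of slice disks, up to an error that lies deep in the derived series. For integers $n\ge0$ these are related by
$$\G_{n+2}\subseteq \W_{n+2}\subseteq \F_n.$$
See \cite[Theorems 8.11 and 8.12]{COT03}, \cite[Corollary 2]{Sch06} and, for links, \cite[Section 5]{Dav23}.

The grope filtration is the most geometric of the three, and the solvable filtration is the one to which obstruction theory applies. It is natural to ask how much is lost in passing from the first to the second. For knots nothing is lost when $n=0$ \cite[Theorem 8.13]{COT03}. For links something is: Otto \cite{Ott14} used Milnor's invariants to show that the two filtrations differ. Gropes of large height have been built for specially designed examples, as in \cite{CT07,Hor10}. We know of no result in the literature which produces them from solvability alone. Two things stand in the way. The 4-manifold in the definition of solvability is not the 4-ball and can have any Betti number. Moreover, membership in the derived series provides only immersed gropes.

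In this paper we determine exactly which solutions come from gropes. Recall that an \emph{$h$-solution} for a link $K$ is a 4-manifold $E$ bounded by the zero surgery on $K$, with $H_1(E)$ freely generated by the meridians, and with a basis for $H_2(E)$ consisting of embedded surfaces $P_1,Q_1,\dots,P_r,Q_r$. These have trivial normal bundles and are disjoint, except that $P_i$ meets $Q_i$ in one point. Writing $G=\pi_1(E)$ and $G^{(k)}$ for its derived series, one requires that $\pi_1(P_i)$ map into $G^{(\lfloor h\rfloor)}$ and $\pi_1(Q_i)$ map into $G^{(\lceil h\rceil)}$. We call the solution \emph{null} if in addition
\begin{equation}\label{eq:null}
[P_i]\longmapsto 0\in H_2\bigl(G/G^{(\lfloor h\rfloor+1)};\Z\bigr)\qquad\text{for every } i.
\end{equation}
Conditions of this shape go back to Dwyer's filtration of second homology; see \cite{FT95,CH08}. Our main result is the following.

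\begin{theorem}\label{thm:main}
Let $h\in\{0,0.5,1,1.5,\dots\}$. A link in $S^3$ bounds disjoint symmetric gropes of height $h+2$ in $B^4$ if and only if it has a null $h$-solution.
\end{theorem}

Condition \eqref{eq:null} holds whenever $\pi_1(P_i)$ lies one step deeper than required. So at most half a step is lost between gropes and solvability.

\begin{corollary}\label{cor:interleave}
For knots and for links, and for every integer $n\ge0$,
$$\F_{n.5}\subseteq\G_{n+2}\subseteq\W_{n+2}\subseteq\F_n.$$
In particular $\bigcap_n\G_n=\bigcap_n\W_n=\bigcap_n\F_n$.
\end{corollary}

By Otto's result, $\F_{n.5}$ cannot in general be replaced by $\F_n$. For knots it can be in the first few cases. We do not address the remaining ones.

\begin{corollary}\label{cor:knots}
For $h\le 1.5$, a knot is $h$-solvable if and only if it bounds a grope of height $h+2$ in $B^4$.
\end{corollary}

The criterion in Theorem~\ref{thm:main} makes no mention of the 4-ball, which has the following effect.

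\begin{corollary}\label{cor:surgery}
Let $h\ge2$. Among links with vanishing linking numbers, membership in $\G_h$ depends only on the homology cobordism class of the zero surgery. A link in $S^3$ which is slice in some homology ball bounds gropes of every height in $B^4$.
\end{corollary}

Our starting point was the work of Davis on links in homology spheres. He proved that every such link is $n$-solvably concordant to a link in $S^3$ \cite{Dav20}, and then that it is Whitney tower concordant to one at any prescribed height \cite{Dav23}. In the introduction of \cite{Dav23} he asked whether the same holds for gropes. We prove Theorem~\ref{thm:main} in a form that covers concordances, and obtain a positive answer together with a uniqueness statement.

\begin{theorem}\label{thm:spheres}
Let $h\ge2$.
\begin{enumerate}
\item Every link in a homology sphere cobounds, with some link in $S^3$, disjoint annular gropes of height $h$ in a simply connected homology cobordism.
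\item If two links in $S^3$ cobound disjoint annular gropes of height $h$ in some homology cobordism, then they do so in $S^3\times[0,1]$.
\end{enumerate}
Thus links in $S^3$ and links in homology spheres have the same height $h$ grope concordance classes.
\end{theorem}

Here is the idea of the proof. A solution is the exterior of a union of disks $A$ in a 4-manifold $X$. We make $X$ simply connected and use Freedman's theorem to compress each $P_i$ to an embedded sphere. Surgery on these spheres turns $X$ into the 4-ball. The compressing disks are allowed to cross $A$. This matters, since the disk embedding theorem is not available in the complement of $A$; indeed it fails for groups containing a nonabelian free group \cite{Ope26}. Each crossing is removed by adding a handle to $A$. One curve on this handle is a meridian of $P_i$, and so bounds a copy of $Q_i$. The other is parallel to a curve on $P_i$, which condition \eqref{eq:null} allows us to take deep in the derived series. Finally, copies of $Q_i$ supply the dual surfaces needed to embed all of the higher stages.

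Our gropes become more complicated as the height grows, and we do not settle the following well known problem. By Corollary~\ref{cor:interleave} its three versions are now equivalent.

\begin{question}
Is a knot in $S^3$ which lies in every term of the grope, Whitney tower or solvable filtration topologically slice?
\end{question}

\subsection*{Outline of paper.}
Section~\ref{sect:defs} contains the definitions, the general form of Theorem~\ref{thm:main}, and the passage from gropes to null solutions. In Section~\ref{sect:growing} we show how dual surfaces convert membership in the derived series into embedded gropes. Section~\ref{sect:main} builds a grope from a null solution and completes the proof of Theorem~\ref{thm:main}. The remaining results are deduced in Section~\ref{sect:apps}.

\section{Symmetric gropes and null solutions.}\label{sect:defs}

Manifolds are compact, oriented and topological, and embedded surfaces are locally flat. We use normal bundles and transversality as provided by \cite[Chapter 9]{FQ90}. A tubular neighborhood of $S$ is denoted $\nu(S)$, and the complement of its interior is the \emph{exterior} of $S$.

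We treat slicing and concordance together. Either $K$ is a link in a homology sphere $Y$, or else $Y=Y_0\sqcup-Y_1$ is a union of two homology spheres and $K=K_0\sqcup -K_1$, where $K_0$ and $K_1$ have equally many components. A \emph{filling} is a connected 4-manifold $X$ with $\bdry X=Y$ and $H_1(X)=0$. Then $H_2(X)$ is free and its intersection form is unimodular. If $H_2(X)=0$ then $X$ is a homology ball or a homology cobordism, and we call it \emph{homologically trivial}. A \emph{spanning surface} is a properly embedded surface with boundary $K$, each component of which is bounded by one component of $K$ in the first case, and by corresponding components of $K_0$ and $K_1$ in the second.

A \emph{symplectic basis} for a surface is a family of simple closed curves $x_j,y_j$, disjoint except that $x_j$ crosses $y_j$ once, with as many pairs on each component as its genus. Cutting along such a family does not disconnect any component.

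\begin{definition}[Compare Definition 7.9 of \cite{COT03} and Definition 2.14 of \cite{Cha14}]
A \emph{grope of height $1$} is a connected surface. A \emph{grope of height $k+1$} consists of a connected surface, its \emph{bottom stage}, with a grope of height $k$ attached along its one boundary circle to each curve of a symplectic basis. For height $k.5$ one attaches gropes of height $k$ to the $x_j$ and of height $k-1$ to the $y_j$.

A grope in a 4-manifold is required to be embedded and \emph{framed}. This means that if a stage $F'$ is attached to a curve $\gamma$ on a stage $F$, then $F'$ leaves $F$ in a normal direction, and the vector field normal to $\gamma$ in $F$ extends to a nowhere zero normal field on $F'$. We say that $K$ \emph{bounds a grope of height $h$} in $X$ if the components of some spanning surface are the bottom stages of disjoint gropes of height $h$.
\end{definition}

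A framed grope has a neighborhood which is the product of a 3-dimensional thickening with an interval \cite[Section 2.1]{FQ90}. In particular it has arbitrarily many disjoint parallel copies. If it has one boundary circle, then the boundaries of the copies can be taken to be pushoffs along any normal field which extends over the bottom stage without zeros.

\begin{remark}\label{rmk:parity}
Suppose the intersection form of the filling $X$ is even, so that $X$ is spin. Let $\gamma$ be a curve on a surface $F\subseteq X$ and let $\widetilde\gamma$ be a pushoff of $\gamma$ to the normal circle bundle of $F$. Frame $\widetilde\gamma$ in this bundle by the normal to $\gamma$ in $F$, or equivalently by the fiber direction. Any immersed surface which is bounded by $\gamma$ and leaves $F$ in the direction of $\widetilde \gamma$ has a normal Euler number relative to this framing. Its parity depends only on $\widetilde\gamma$, and we call $\widetilde\gamma$ \emph{even} if this number is even. Winding $\widetilde\gamma$ once more around the fiber changes the resulting framing of $\gamma$ in $X$ by the generator of $\pi_1(SO(3))$, and so changes the parity. Thus every curve has an even pushoff.
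\end{remark}

A curve or connected subspace $S$ of a connected space $Z$ \emph{has depth $d$ in $Z$} if $\pi_1(S)$ maps into $\pi_1(Z)^{(d)}$. This does not depend on basepoints, and it implies that $S$ has every smaller depth. A connected sum of surfaces of depth $d$ has depth $d$. For the rest of the paper, given $h$ we write
$$n=\lfloor h\rfloor,\qquad n'=\lceil h\rceil,\qquad\text{so that } n\le n'\le n+1.$$

\begin{definition}[Compare Definition 2.3 of \cite{Dav20}]\label{defn:solution}
An \emph{$h$-solution} for $K$ consists of a filling $X$, a spanning surface $A$ of genus zero with exterior $E$, and closed connected surfaces $P_1,Q_1,\dots,P_r,Q_r\subseteq E$ such that:
\begin{enumerate}
\item they have trivial normal bundles and are disjoint, except that $P_i$ meets $Q_i$ transversely in one point;
\item their classes form a basis for $H_2(X)$;
\item $P_i$ has depth $n$ and $Q_i$ has depth $n'$ in $E$.
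\end{enumerate}
It is \emph{null} if \eqref{eq:null} holds with $G=\pi_1(E)$. We write $P=\bigcup P_i$ and $Q=\bigcup Q_i$.
\end{definition}

When $Y$ is connected this agrees with the definition in the introduction, which is the one used for instance in \cite{DMOP19}. Indeed, attaching 2-handles to $E$ along the meridians produces $X$, and their cocores form $A$. Conversely, (2) shows that the disks in $A$ are nullhomologous, so they induce the zero framings and $E$ has the required boundary and homology. When $Y$ has two components and $h$ is an integer, this is the $h$-solvable concordance of \cite{Dav20}. The form on $H_2(X)$ is hyperbolic, so Remark~\ref{rmk:parity} applies to every solution.

Here is the general form of our main result.

\begin{theorem}\label{thm:general}
For $h\in\{0,0.5,1,\dots\}$ the following are equivalent.
\begin{enumerate}
\item $K$ bounds a grope of height $h+2$ in a simply connected, homologically trivial filling.
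\item $K$ bounds a grope of height $h+2$ in a homologically trivial filling.
\item $K$ has a null $h$-solution.
\end{enumerate}
\end{theorem}

Clearly (1) implies (2). We end this section by showing that (2) implies (3). The construction is that of \cite[Theorem 8.11]{COT03}, and we need only observe that it gives a null solution.

\begin{proposition}\label{prop:easy}
If $K$ bounds a grope of height $h+2$ in a homologically trivial filling, then $K$ has a null $h$-solution.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the union of the bottom stages, $Z$ its exterior, and $x_j,y_j$ its symplectic basis. Let $F_j'$ and $F_j$ be the stages attached to $x_j$ and $y_j$. These are the bottom stages of gropes of heights $n'+1$ and $n+1$ respectively. So $F_j'\cap Z$ has depth $n'$ in $Z$, the surface $F_j\cap Z$ has depth $n$, and its boundary $\widetilde y_j$ has depth $n+1$.

Perform surgery on the filling along a curve in $F'_j\cap\interior\nu(\Sigma)$ parallel to $x_j$, for each $j$, using the framing of the grope. Call the result $X$. The curve cuts $F_j'$ into two pieces, and in $X$ these can be capped by disjoint disks. One piece becomes a framed compressing disk for $\Sigma$. The other becomes a closed surface $Q_j$ with trivial normal bundle. Compressing $\Sigma$ gives a spanning surface $A$ of genus zero, whose exterior $E$ contains $Z$ and the $Q_j$.

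Let $T_j$ be the restriction to $y_j$ of the normal circle bundle of $\Sigma$, pushed slightly into $Z$. This torus meets $Q_j$ in one point and meets $F_j$ in a circle. Cut $T_j$ along that circle and glue in two parallel copies of the part of $F_j$ which it bounds. The resulting surface $P_j\subseteq Z$ has depth $n$ and is homologous to $T_j$ in $Z$. The surfaces $P_j,Q_j$ satisfy (1) and (3) of Definition~\ref{defn:solution}. They span a unimodular sublattice of $H_2(X)$ of full rank, so they satisfy (2). Finally $\widetilde y_j$ is trivial in $\Gamma=G/G^{(n+1)}$. Hence $T_j\to K(\Gamma,1)$ extends over a solid torus, and \eqref{eq:null} holds.
\end{proof}

\section{Growing embedded gropes}\label{sect:growing}

To build an embedded grope one must repeatedly pass to the exterior of what has been built so far. The first lemma says when depth survives this. Its proof is a standard argument; compare \cite[Theorem 8.1]{Coc04}.

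\begin{lemma}\label{lem:depth}
Let $Z'\subseteq Z$ be connected 4-manifolds such that $\pi_1(Z')\to\pi_1(Z)$ is onto. Suppose that its kernel is normally generated by curves, each of which bounds a surface in $Z'$ having depth $d$ in $Z$. Then for $k\le d+1$, a subspace of $Z'$ which has depth $k$ in $Z$ has depth $k$ in $Z'$.
\end{lemma}

\begin{proof}
Put $\pi=\pi_1(Z')$ and let $J$ be the kernel. The preimage of $\pi_1(Z)^{(k)}$ is $\pi^{(k)}J$. By hypothesis $J\subseteq[\pi^{(d)}J,\pi^{(d)}J]$. So if $J\subseteq\pi^{(k)}$ with $k\le d$, then $J\subseteq\pi^{(k+1)}$. By induction $J\subseteq\pi^{(d+1)}$, and the claim follows.
\end{proof}

In our applications $Z$ is recovered from $Z'$ by gluing in disk bundles over surfaces along their circle bundles. By van Kampen's theorem the map is then onto, and the kernel is normally generated by the fibers.

The second lemma is a version of Norman's trick \cite{Nor69} in which the duals need not be spheres.

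\begin{lemma}\label{lem:norman}
Let $Z$ be a connected 4-manifold and let $\gamma_1,\dots,\gamma_k\subseteq\bdry Z$ be disjoint curves of depth $d\ge1$. Let $U_1,\dots,U_k\subseteq \bdry Z$ be closed connected oriented surfaces of depth $d-1$, possibly meeting each other, such that $U_i$ meets $\gamma_j$ transversely in $\delta_{ij}$ points. Then the $\gamma_i$ bound disjoint properly embedded connected surfaces $F_i$ of depth $d-1$. If $Z$ lies in a spin filling and the $\gamma_i$ are even pushoffs as in Remark~\ref{rmk:parity}, then we may arrange that their framings extend over the $F_i$.
\end{lemma}

\begin{proof}
Each $\gamma_i$ is a product of commutators of elements of $\pi_1(Z)^{(d-1)}$, so it bounds an immersed surface $F_i$ of depth $d-1$. Put these surfaces in general position, with $F_i$ meeting a collar $\bdry Z\times[0,1]$ in $\gamma_i\times[0,1]$. Adding a local kink changes the normal Euler number by $\pm2$. In the even case we use this to make each relative Euler number zero.

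For each double point choose one of its two sheets, say on $F_i$, and a level $s\in(0,1)$, using different levels for different double points. The surface $U_i\times\{s\}$ meets $F_i$ in one point and misses the other $F_j$. Join this point to the double point by an arc in $F_i$. Choose these arcs to be disjoint and to avoid all the other double points and endpoints. Now tube the other sheet of the double point into $U_i\times\{s\}$ along the arc. This removes both intersection points and creates none. It changes one of the surfaces by connected sum with a suitably oriented copy of $U_i$, which has depth $d-1$ and trivial normal bundle. So depths and Euler numbers are preserved.
\end{proof}

Once the meridians of a surface are deep, its normal circle bundle contains all of the duals that we need. The use of these tori is familiar from \cite[Chapter 2]{FQ90}.

\begin{proposition}\label{prop:grow}
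Let $Z$ be a connected codimension zero submanifold of a spin filling. Let $F_1,\dots,F_k$ be connected surfaces in the filling, each with one boundary circle, with disjoint tubular neighborhoods $F_i\times D^2$ which meet $Z$ exactly in $F_i\times S^1\subseteq\bdry Z$. Suppose that $F_i\times S^1$ has depth $d_i$ in $Z$. Then the $F_i$ are the bottom stages of disjoint gropes of heights $d_i+1$ in $Z\cup\bigcup_i F_i\times D^2$.
\end{proposition}

\begin{proof}
We induct on $d=\max d_i$. If $d=0$ there is nothing to prove. Otherwise choose a symplectic basis on each $F_i$ with $d_i=d$, and choose an even pushoff $\widetilde\gamma$ of each basis curve $\gamma$. Make the pushoffs disjoint by using different directions at each crossing. They have depth $d$.

If $\gamma^*$ is the curve dual to $\gamma$, let $U_\gamma\subseteq F_i\times S^1$ be the torus lying over a parallel copy of $\gamma^*$. It has depth $d$, meets $\widetilde\gamma$ once, and misses the other pushoffs. By Lemma~\ref{lem:norman} the curves $\widetilde\gamma$ bound disjoint surfaces $F_\gamma\subseteq Z$ of depth $d-1$ over which the framings extend. We attach them to the $F_i$ by radial annuli.

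Let $Z'$ be the exterior of the $F_\gamma$ in $Z$. The meridian of $F_\gamma$ bounds a punctured copy of $U_\gamma$, so Lemma~\ref{lem:depth} applies with this $d$. The circle bundle $F_\gamma\times S^1$ has depth $d-1$ in $Z$, where its fiber is trivial, and hence has depth $d-1$ in $Z'$. Likewise each $F_i\times S^1$ with $d_i<d$ still has depth $d_i$ in $Z'$. Apply the inductive hypothesis to $Z'$, the $F_\gamma$, and these remaining $F_i$.
\end{proof}

\section{Constructing gropes from null solutions: The proof of Theorem~\ref{thm:main}.}\label{sect:main}

Proposition~\ref{prop:grow} cannot be applied to a spanning surface, since its meridians are homologically essential. The first two stages of the grope must be found by other means. We begin by improving the solution.

\begin{lemma}\label{lem:simply}
If $K$ has a null $h$-solution, then it has one for which the exterior of $P$ in $X$ is simply connected.
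\end{lemma}

\begin{proof}
Let $V$ be the exterior of $P$ in $X$, and let $Z$ be the exterior of $P\cup Q$ in $E$. The group $H_1(V)$ is generated by the meridians of the $P_i$, and these bound punctured copies of the $Q_i$. So $\pi_1(V)$ is perfect. Since $\pi_1(Z)\to\pi_1(V)$ is onto, so is its restriction to $\pi_1(Z)^{(n+2)}$. Choose disjoint circles $\delta_1,\dots,\delta_s\subseteq Z$ of depth $n+2$ which normally generate $\pi_1(V)$.

Apply Lemma~\ref{lem:norman} in the exterior of these circles in $Z$, which has the same fundamental group as $Z$. The curves are pushoffs of the $\delta_l$, and the duals are their linking spheres. We obtain disjoint surfaces $F_l$ of depth $n+1$. Perform surgery on each $\delta_l$ using the framing determined by $F_l$. Then $F_l$ caps off to a closed surface $P_{r+l}$ with trivial normal bundle, which meets the linking sphere $Q_{r+l}$ once.

The surgeries increase the rank of $H_2(X)$ by $2s$ and keep $H_1(X)=0$. The old and new surfaces together span a unimodular sublattice of full rank, so they form a basis. The group $G$ is replaced by a quotient, so the conditions on the old surfaces persist. The new $Q_{r+l}$ are spheres, and the new $P_{r+l}$ have depth $n+1$ and so satisfy \eqref{eq:null}. Thus we again have a null $h$-solution. The surgeries kill $\pi_1(V)$. Removing the $P_{r+l}$ does not change this, since their meridians bound punctured spheres.
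\end{proof}

Fix a null $h$-solution as in Lemma~\ref{lem:simply}. The next lemma is the only place where \eqref{eq:null} is used.

\begin{lemma}\label{lem:cut}
There are disjoint closed connected surfaces $R_1,\dots,R_r\subseteq E$, with union $R$, such that:
\begin{enumerate}
\item $R_i$ is homologous to $P_i$ and disjoint from $P$, and it meets $Q$ transversely in a single point $z_i\in Q_i$;
\item the exterior of $R$ in $X$ is simply connected;
\item $R$ has a symplectic basis $x_j,y_j$, avoiding the $z_i$, in which every $y_j$ has depth $n+1$ in $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with parallel copies $P_i'$ of the $P_i$. Their meridians bound immersed disks in their complement in $X$. Let $\Gamma=G/G^{(n+1)}$. Oriented bordism agrees with homology in dimension two, so by \eqref{eq:null} the map $P'_i\to K(\Gamma,1)$ extends over a connected oriented 3-manifold. Split this 3-manifold as the union of a handlebody $H_i$ and a copy of $P_i'\times[0,1]$ with 1-handles attached.

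Since $G\to\Gamma$ is onto, the cores of the 1-handles are homotopic in $K(\Gamma,1)$, relative to their endpoints, to arcs in $E$. By general position we may take these arcs to be disjointly embedded, with interiors missing all of the surfaces and immersed disks above. Add a thin tube to $P'_i$ along each arc, compatibly with the orientation, and call the result $R_i$. Then (1) is clear. The meridians of $R$ still bound immersed disks in its complement and $X$ is simply connected, so (2) holds. By construction $R_i\to K(\Gamma,1)$ extends over $H_i$. Take the $y_j$ to be the boundaries of a complete system of meridian disks for the $H_i$, and take the $x_j$ to be dual curves.
\end{proof}

We now compress $R$ along the $x_j$. We use the simply connected case of Freedman's disk embedding theorem, including the existence of dual spheres.

\begin{theorem*}[Theorem 5.1A of \cite{FQ90}; see \cite{PRT20} for the duals]
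Let $V$ be a simply connected 4-manifold. Let $f_j$ be properly immersed disks with disjointly embedded boundaries. Suppose there are framed immersed spheres $g_j$ with intersection numbers $f_j\cdot g_k=\delta_{jk}$ and $g_j\cdot g_k=0$. Then there are disjointly embedded disks with the same framed boundaries as the $f_j$, and immersed spheres geometrically dual to these disks.
\end{theorem*}

Choose a neighborhood $R\times D^2$ which misses $A\cup P$ and meets $Q$ in the fibers over the $z_i$. Let $V$ be the exterior of $R$ in $X$. Choose an even pushoff $\widetilde x_j\subseteq R\times S^1$ of each $x_j$. It bounds an immersed disk $f_j$ in $V$, and after adding kinks its framing extends over $f_j$. Let
$$T_j=y_j\times S^1\subseteq\bdry V.$$
These tori are disjoint, they have trivial normal bundles, and $T_k$ meets $\widetilde x_j$ in $\delta_{jk}$ points. By the Hurewicz theorem they are homologous to immersed spheres $g_j$, which can be framed by adding kinks. The theorem gives disjoint embedded disks $C_j\subseteq V$ bounded by the framed curves $\widetilde x_j$. Because of the dual spheres, their complement in $V$ is simply connected.

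Make $C=\bigcup C_j$ transverse to $A$, $P$ and $Q$, and set
$$N=(R\times D^2)\cup\bigcup_j(C_j\times D^2).$$
Thus $N$ is obtained from $R\times D^2$ by attaching 2-handles, and these meet $A\cup P\cup Q$ in disks $\{p\}\times D^2$. The attaching region of $C_j\times D^2$ removes one disk from $T_j$. For each point $p\in C_j\cap(A\cup P\cup Q)$ choose an arc $\alpha_p\subseteq C_j$ from the center of that disk to $p$, avoiding the other such points, and put
$$T(p)=(T_j\cap\bdry N)\cup(\alpha_p\times S^1)\subseteq\bdry N.$$
This is a punctured torus with boundary $\{p\}\times S^1$. It is otherwise disjoint from $A\cup P\cup Q$. It has depth $n+1$ in $E$, because $y_j$ does and the fiber of $R\times S^1$ is trivial in $E$.

The higher stages of our grope will be parallel copies of those in the following lemma, whose proof we postpone to the end of the section.

\begin{lemma}\label{lem:outside}
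There are disjoint properly embedded gropes $\mathcal Y_j$ and $\mathcal Q_i$ in $E\setminus\interior N$ such that:
\begin{enumerate}
\item $\mathcal Y_j$ has height $n+1$, and its boundary $\widetilde y_j\subseteq (R\times S^1)\cap\bdry N$ is a pushoff of a parallel copy of $y_j$, whose framing extends over the bottom stage;
\item $\mathcal Q_i$ has height $n'+1$, its boundary is the fiber $\{z_i\}\times S^1$, and the constant normal field given by a tangent vector to $R$ at $z_i$ extends over the bottom stage.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
In view of Proposition~\ref{prop:easy} it remains to show that (3) implies (1). We keep the notation above. Let $\bdry N\times[0,1]$ be a thin collar inside $N$, with $\bdry N\times\{1\}=\bdry N$, which meets $A$ in vertical annuli. Let $N_0$ be the rest of $N$.

First we construct the filling. Extend the $C_j$ radially to $R$ and use them to compress $R$. Since the framings extend, this gives disjoint embedded spheres $S_i\subseteq\interior N_0$ homologous to the $P_i$. In particular they have trivial normal bundles. The complement of the $S_i$ has fundamental group normally generated by their meridians. These lie in $X\setminus\interior N$, which is simply connected, so the complement is simply connected. Let $X'$ be the result of surgery on the $S_i$. Then $X'$ is a simply connected filling with $\chi(X')=\chi(X)-2r$, and therefore $H_2(X')=0$. It contains $X\setminus N_0$, so it is enough to find a grope there.

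Next we construct the bottom stage. Choose distinct levels $s_p\in(0,1)$ for the points $p\in A\cap C$. For each such $p$, remove from $A$ the disk through $p$ bounded by $\bdry T(p)\times\{s_p\}$, and glue in $T(p)\times\{s_p\}$. The result is an embedded spanning surface $\Sigma\subseteq X\setminus N_0$ with one handle for each $p$.

Suppose $p\in C_j$ and $y_j\subseteq R_i$. Take one parallel copy of $\mathcal Y_j$ and one of $\mathcal Q_i$ for $p$, and denote their boundaries by $y(p)$ and $\{z(p)\}\times S^1$. All of these copies are disjoint. We may assume that the curves $y(p)$ for $p\in A\cap C_j$ are translates of $\widetilde y_j$ in the direction normal to $y_j$ in $R$, that they lie on one side of $T_j$, and that those with larger $s_p$ are closer to $T_j$. We join the two copies to the handle $T(p)\times\{s_p\}$ by annuli as follows.

For the first, translate $y(p)$ onto $T_j$ within level $s_p$, and add $y(p)\times[s_p,1]$ to the trace of this motion. For the second, choose an arc $\beta_p\subseteq R_i$ which starts on $y_j$, leaves it on the other side, and ends at $z(p)$. Since a symplectic basis does not disconnect $R_i$, we may assume that $\beta_p$ otherwise avoids the basis curves, the projections of the attaching regions and of all curves $y(p')$, and the other points $z(p')$. The second annulus is
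$$(\beta_p\times S^1\times\{s_p\})\cup(\{z(p)\}\times S^1\times[s_p,1]).$$
The inner ends of the two annuli cross once and form a symplectic basis for the handle. Horizontal pieces belonging to different points $p$ lie in different levels. The vertical pieces are disjoint from each other, from $\Sigma$, and, by our choices, from the horizontal pieces belonging to other points. So the union of $\Sigma$, the annuli, and the copies of $\mathcal Y_j$ and $\mathcal Q_i$ is embedded.

It remains to check the framings of the second stages. On the first annulus the required normal field is the fiber direction, which extends by Lemma~\ref{lem:outside}(1). On the second it is the tangent to $y_j$. This continues as the normal to $\beta_p$ in $R$, is constant along $\{z(p)\}\times S^1$, and extends by Lemma~\ref{lem:outside}(2). Thus each symplectic pair on $\Sigma$ bounds gropes of heights $n'+1$ and $n+1$, and $K$ bounds a grope of height $h+2$ in $X'$.
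\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A simply connected homology ball with boundary $S^3$ is homeomorphic to $B^4$ relative to its boundary \cite{Fre82}. So this is the case $Y=S^3$ of Theorem~\ref{thm:general}.
\end{proof}

We close the section with the postponed proof.

\begin{proof}[Proof of Lemma~\ref{lem:outside}]
Let $Z_1=E\setminus\interior N$. We first move $P$ and $Q$ off the 2-handles, just as we did for $A$, but using a collar of $\bdry N$ on the outside of $N$. For each $p\in C\cap(P\cup Q)$, replace a disk about $p$ by a copy of $T(p)$, with each copy in its own level of the collar. We obtain surfaces $\widehat P_i$ and $\widehat Q_i$ in $E$, disjoint except that $\widehat P_i$ meets $\widehat Q_i$ once. The $\widehat P_i$ miss $N$, and $\widehat Q_i\cap N=\{z_i\}\times D^2$. Since the $T(p)$ have depth $n+1\ge n'$, the surface $\widehat P_i$ has depth $n$ and $\widehat Q_i$ has depth $n'$ in $E$. The tori $T_j$ are nullhomologous in $X$, so $\widehat Q_i$ has trivial normal bundle. Hence the constant normal field on $\{z_i\}\times S^1$ extends over $Q_i^\circ=\widehat Q_i\cap Z_1$.

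Let $Z_2$ be the exterior of the $Q^\circ_i$ in $Z_1$. We recover $E$ from $Z_2$ by gluing in disk bundles over the $Q_i^\circ$, then over the $C_j\cap E$, and then over the $R_i$. Their fibers bound, respectively, the surfaces $\widehat P_i\cap Z_2$, the punctured tori $T_j\cap\bdry N$, and pushoffs of the $Q_i^\circ$. All of these lie in $Z_2$ and have depth $n$ in $E$. By Lemma~\ref{lem:depth},
\begin{equation}\label{eq:inherit}
\text{for $k\le n+1$, a subspace of $Z_2$ of depth $k$ in $E$ has depth $k$ in $Z_2$.}
\end{equation}

Let $\widetilde y_j$ be an even pushoff of a parallel copy of $y_j$, chosen to miss the attaching regions. By \eqref{eq:inherit} it has depth $n+1$ in $Z_2$, and the circle bundle $Q_i^\circ\times S^1$ has depth $n'$ in $Z_2$.

We construct a dual surface for $\widetilde y_j$ in $\bdry Z_2$. Suppose $y_j\subseteq R_i$, and let $R_i^\circ$ be $R_i$ with the disk $R_i\cap\nu(\widehat Q_i)$ removed. Drag a finger from a parallel copy of $x_j$ to this disk, in the complement of the basis curves. This gives a properly embedded arc $\xi_j\subseteq R_i^\circ$ which crosses $y_j$ once and misses the other basis curves. The annulus $\xi_j\times S^1$ lies in $\bdry Z_2$. Its two boundary circles bound disjoint pushoffs of $Q_i^\circ$ in $Q_i^\circ\times S^1$. Let $U_j$ be the union of the annulus and these two pushoffs. Then $U_j$ is a closed orientable surface of depth $n'\ge n$ in $Z_2$, and it meets $\widetilde y_k$ in $\delta_{jk}$ points.

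By Lemma~\ref{lem:norman} the $\widetilde y_j$ bound disjoint surfaces $F_j\subseteq Z_2$ of depth $n$ over which their framings extend. Let $Z_3$ be the exterior of the $F_j$ in $Z_2$. The meridian of $F_j$ bounds a punctured copy of $U_j$, so Lemma~\ref{lem:depth} applies with $d=n$. It shows that $F_j\times S^1$ has depth $n$ in $Z_3$ and that $Q_i^\circ\times S^1$ has depth $n'$ in $Z_3$. By Proposition~\ref{prop:grow}, the $F_j$ and the $Q_i^\circ$ are the bottom stages of disjoint gropes in $Z_1$ of heights $n+1$ and $n'+1$. These are the $\mathcal Y_j$ and the $\mathcal Q_i$.
\end{proof}

\section{Comparing the filtrations and links in homology spheres}\label{sect:apps}

\begin{proof}[Proof of Corollary~\ref{cor:interleave}]
In an $n.5$-solution one family of surfaces has depth $n+1$ and the other has depth $n$. Rename them so that the deeper family is $P$. Then each $P_i$ maps trivially to $K(G/G^{(n+1)},1)$, so we have a null $n$-solution. Theorem~\ref{thm:main} gives $\F_{n.5}\subseteq\G_{n+2}$. The other two inclusions were recalled in the introduction.
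\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knots}]
By Theorem~\ref{thm:main} it suffices to make an $h$-solution for a knot null. If $h<1$ then $G/G^{(1)}\cong\Z$ has no second homology, and there is nothing to do.

Suppose $h$ is $1$ or $1.5$, and let $t\in G$ be a meridian. The module $B=G^{(1)}/G^{(2)}$ is finitely generated over $\Z[t^{\pm1}]$, and $(t-1)B=B$ because $H_1(E)\cong\Z$. So $B$ is annihilated by some $f(t)=\sum c_et^e$ with $f(1)=1$. Let $a_1,\dots,a_k\in G^{(1)}$ generate $B$ as a module. Take the connected sum of $E$ with $k$ copies of $S^1\times S^3$, introducing generators $u_1,\dots,u_k$. Then perform surgery on circles, disjoint from $P\cup Q$, which represent
$$a_l^{-1}\prod_e\bigl(t^{-e}u_lt^{e}\bigr)^{c_e},\qquad l=1,\dots,k.$$
These circles are homologous to the $u_l$, so the combined operation does not change integral homology. We get a new $h$-solution with the same surfaces. Call its group $\widetilde G$, and let $\widetilde B=\widetilde G^{(1)}/\widetilde G^{(2)}$. Every element in the image of $B\to\widetilde B$ is divisible by $f(t^{-1})$ and annihilated by $f(t)$.

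Since $P_i$ has depth $1$, its class in $H_2(\widetilde G/\widetilde G^{(2)})$ is the image of a sum of elements $a\wedge b\in\bigwedge^2\widetilde B=H_2(\widetilde B)$, with $a$ and $b$ in the image of $B$. Conjugation by $t$ acts trivially on $H_2(\widetilde G/\widetilde G^{(2)})$. So if $a=f(t^{-1})u$, then $a\wedge b$ has the same image as $u\wedge f(t)b=0$. Thus the new solution is null.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surgery}]
Gluing a homology cobordism to the boundary of $E$ does not change its homology. The depths of the surfaces and condition \eqref{eq:null} are preserved by any homomorphism of fundamental groups. So a null solution for one zero surgery gives a null solution for any other in the same homology cobordism class, and Theorem~\ref{thm:main} gives the first claim. The exterior of a system of slice disks in a homology ball is a solution with $r=0$. It is a null $h$-solution for every $h$, which gives the second.
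\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
Let $K_0$ be a link in a homology sphere, and choose an integer $m\ge h$. By \cite[Theorem 1.2]{Dav20}, which is reproved in \cite{Dav23}, there is a link $K_1\subseteq S^3$ which is $m$-solvably concordant to $K_0$. That is, $K_0\sqcup-K_1$ has an $m$-solution in the sense of Definition~\ref{defn:solution}. All of its surfaces have depth $m\ge\lfloor h-2\rfloor+1$, so it is a null $(h-2)$-solution. Theorem~\ref{thm:general} now gives (1).

For (2), Theorem~\ref{thm:general} shows that the two links cobound gropes of height $h$ in a simply connected homology cobordism from $S^3$ to $S^3$. This is homeomorphic to $S^3\times[0,1]$ by \cite{Fre82}. Parts (1) and (2) say that the map from grope concordance classes of links in $S^3$ to grope concordance classes of links in homology spheres is surjective and injective, respectively.
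\end{proof}

\begin{thebibliography}{DMOP19}

\bibitem[Cha14]{Cha14} J.~C. Cha, \emph{Symmetric Whitney tower cobordism for bordered 3-manifolds and links}, Trans. Amer. Math. Soc. \textbf{366} (2014), 3241--3273.

\bibitem[Coc04]{Coc04} T.~D. Cochran, \emph{Noncommutative knot theory}, Algebr. Geom. Topol. \textbf{4} (2004), 347--398.

\bibitem[CH08]{CH08} T.~D. Cochran and S.~Harvey, \emph{Homology and derived series of groups II: Dwyer's theorem}, Geom. Topol. \textbf{12} (2008), 199--232.

\bibitem[COT03]{COT03} T.~D. Cochran, K.~E. Orr and P.~Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. (2) \textbf{157} (2003), 433--519.

\bibitem[CT07]{CT07} T.~D. Cochran and P.~Teichner, \emph{Knot concordance and von Neumann $\rho$-invariants}, Duke Math. J. \textbf{137} (2007), 337--379.

\bibitem[Dav20]{Dav20} C.~W. Davis, \emph{Topological concordance of knots in homology spheres and the solvable filtration}, J. Topol. \textbf{13} (2020), 343--355.

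\bibitem[Dav23]{Dav23} C.~W. Davis, \emph{Whitney tower concordance and knots in homology spheres}, arXiv:2303.14509.

\bibitem[DMOP19]{DMOP19} C.~W. Davis, T.~Martin, C.~Otto and J.~Park, \emph{Every genus one algebraically slice knot is 1-solvable}, Trans. Amer. Math. Soc. \textbf{372} (2019), 3063--3082.

\bibitem[Fre82]{Fre82} M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[FQ90]{FQ90} M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[FT95]{FT95} M.~H. Freedman and P.~Teichner, \emph{4-manifold topology II: Dwyer's filtration and surgery kernels}, Invent. Math. \textbf{122} (1995), 531--557.

\bibitem[Hor10]{Hor10} P.~D. Horn, \emph{The non-triviality of the grope filtrations of the knot and link concordance groups}, Comment. Math. Helv. \textbf{85} (2010), 751--773.

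\bibitem[Nor69]{Nor69} R.~A. Norman, \emph{Dehn's lemma for certain 4-manifolds}, Invent. Math. \textbf{7} (1969), 143--147.

\bibitem[Ope26]{Ope26} OpenAI, \emph{A boundary-only obstruction to four-dimensional disk embedding}, preprint, September 2026.

\bibitem[Ott14]{Ott14} C.~Otto, \emph{The $(n)$-solvable filtration of link concordance and Milnor's invariants}, Algebr. Geom. Topol. \textbf{14} (2014), 2627--2654.

\bibitem[PRT20]{PRT20} M.~Powell, A.~Ray and P.~Teichner, \emph{The 4-dimensional disc embedding theorem and dual spheres}, arXiv:2006.05209.

\bibitem[Sch06]{Sch06} R.~Schneiderman, \emph{Whitney towers and gropes in 4-manifolds}, Trans. Amer. Math. Soc. \textbf{358} (2006), 4251--4278.

\end{thebibliography}

\end{document}
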